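# The homotopy type of spaces of minimal surfaces with ends of finite total curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that complete minimal surfaces of finite total curvature satisfy the full homotopy principle. On any punctured compact Riemann surface, the nonflat ones form a homotopy dense subset of the space of all nonflat conformal minimal immersions into $\mathbb R^n$. This solves a problem of Alarcón, Forstnerič and Lárusson. We then allow moving ends and branch points on an arbitrary open Riemann surface and determine the weak homotopy types of the resulting spaces. This solves a problem of Alarcón and Forstnerič. Finally, we prove Osserman's conjectured bound of two omitted values for surfaces with vanishing flux.

## 1. Results

Throughout, $M$ is a connected open Riemann surface, $z:M\to\mathbb C$ is a fixed holomorphic immersion, and $n\ge3$. Put
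$$A=\{v\in\mathbb C^n\setminus\{0\}: v\cdot v=0\},\qquad \bar A=A\cup\{0\},\qquad Q=A/\mathbb C^*,\qquad V=A/\mathbb R_{>0}.$$
Thus $V$ is the Stiefel manifold of 2-frames in $\mathbb R^n$. Since $Q$ is simply connected, $\pi_1(V)$ is generated by the loop $e^{it}v$.

Up to translation, a conformal minimal immersion $u:M\to\mathbb R^n$ is a holomorphic 1-form $\phi=2\partial u=f\,dz$ with values in $A$ and exact real part. Its *flux* is the class of $\operatorname{Im}\phi$. It is *nonflat* if its Gauss map $M\to Q$ is nonconstant, and *full* if the Gauss image lies in no hyperplane. Mapping spaces carry the compact-open topology.

### 1.1. Complete surfaces of finite total curvature

Let $M=\overline M\setminus E$, where $\overline M$ is compact of genus $\gamma$ and $E\neq\emptyset$ is finite. We call such an $M$ *affine*. By Chern and Osserman [O], $u$ is complete with finite total curvature exactly when $\phi$ has a pole at every point of $E$. The total curvature is then $-2\pi(2\gamma-2+\text{the sum of the pole orders})$.

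Let $\mathcal M$ be the space of nonflat conformal minimal immersions $M\to\mathbb R^n$. Let $\mathcal M_d$ be the finite-dimensional subspace of complete ones with total curvature at least $-2\pi d$, and put $\mathcal M_\infty=\bigcup_d\mathcal M_d$. The following was known.

- Forstnerič and Lárusson [FL] proved that $\mathcal M$ is an absolute neighbourhood retract (ANR), as is its subspace of immersions with vanishing flux. They also proved that $\mathcal M\to\mathcal C(M,V)$ is a weak homotopy equivalence.
- $\mathcal M_\infty$ is dense in $\mathcal M$, and it meets every path component (López [L], Alarcón–López [ALo], Alarcón–Lárusson [ALa]).
- Alarcón, Forstnerič and Lárusson [AFL] proved that $\mathcal M_\infty$ is weakly equivalent to the space of algebraic 1-forms with values in $A$.

The homotopy type of $\mathcal M_\infty$ was left open in [AFL]. Even injectivity of $\pi_0(\mathcal M_\infty)\to\pi_0(\mathcal M)$ was only conjectured there, and it was unknown whether $\mathcal M_\infty$ is an ANR.

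**Theorem 1.** *Let $M$ be affine.*

*(a) There is a homotopy $H_t:\mathcal M\to\mathcal M$ with $H_0=\mathrm{id}$ and $H_t(\mathcal M)\subset\mathcal M_\infty$ for every $t>0$. The space $\mathcal M_\infty$ is an ANR.*

*(b) The map $\varinjlim_d\pi_k(\mathcal M_d)\to\pi_k(\mathcal M)$ is bijective for every $k\ge0$ and every base point.*

*The same holds for the subspaces of immersions with vanishing flux.*

By (a), $\mathcal M_\infty\hookrightarrow\mathcal M$ is a genuine homotopy equivalence. So is the inclusion into $\mathcal M$ of every intermediate space, for example the space of proper nonflat immersions. Part (b) is a stabilisation theorem in the spirit of Segal's theorem on rational functions [S].

Combining (b) with [FL] and the Smale–Hirsch theorem gives a classification. *Two elements of $\mathcal M_\infty$ are isotopic through complete conformal minimal immersions of uniformly bounded total curvature if and only if they are regularly homotopic as smooth immersions.* There are $2^{2\gamma+|E|-1}$ classes for $n=3$, and one for $n\ge4$. The total curvature need not be constant along the isotopy, since curvature can escape through the ends.

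### 1.2. Moving ends and branch points

Now let $M$ be arbitrary. Following Alarcón and Forstnerič [AF], let $\mathrm{CMI}_{\rm br,s}$ be the space of maps $u=\operatorname{Re}\int f\,dz$, where $f\not\equiv0$ is meromorphic with values in $\bar A$ and $\operatorname{Re}(f\,dz)$ is exact off the poles. Zeros of $f$ are branch points, and poles are complete ends of finite total curvature. Convergence means convergence of $f$ in $\mathcal O(M,\mathbb{CP}^n)$ and of $u$ at one point that is not a pole.

The subspaces $\mathrm{CMI}_{\rm br}$, $\mathrm{CMI}_{\rm s}$ and $\mathrm{CMI}$ consist of the maps with no poles, with no zeros, and with neither.

The main results of [AF] say that the four inclusions between the subspaces of full maps, and the inclusion $\mathrm{CMI}\subset\mathrm{CMI}_{\rm br}$, are surjective on path components. Problem 1.5 of [AF] asks whether they are bijective on path components, and whether they are weak equivalences.

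Let $Z$ be obtained from $V$ by attaching one copy of $V\times\overline{\mathbb D}$ for each integer $m\ge2$, by the rule
$$(v,\zeta)_m\sim\zeta^{-m}v\qquad(|\zeta|=1).$$

**Theorem 2.** *There are weak homotopy equivalences*
$$\mathrm{CMI}\simeq\mathcal C(M,V),\qquad \mathrm{CMI}_{\rm br}\simeq\mathrm{point},\qquad \mathrm{CMI}_{\rm s}\simeq\mathcal C(M,Z),\qquad \mathrm{CMI}_{\rm br,s}\simeq\mathcal C(M,Z/V),$$
*compatible up to homotopy with the natural maps. In each case the inclusion of the subspace of full maps is a weak equivalence.*

*Consequently, none of the five inclusions in the problem of [AF] is a weak equivalence, for any $M$ and $n$. The spaces that allow singularities are always path connected. Bijectivity on path components fails exactly when the source consists of nonsingular immersions, $n=3$, and $H_1(M,\mathbb Z)\ne0$.*

For nonflat immersions, the first equivalence is due to [FL].

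### 1.3. A limit to flexibility

Osserman proved that the Gauss map of a nonflat complete minimal surface of finite total curvature in $\mathbb R^3$ omits at most three values, and he asked whether three can occur [O]. The bound two is known in genus zero, in genus one with a nonembedded end, and for total curvature greater than $-20\pi$; see [K]. A general proof was announced in [JM], but the problem continues to be listed as open [Ma]. We settle the case of algebraic null curves, in every genus and degree. We make no claim about nonzero flux.

**Theorem 3.** *The Gauss map of a nonflat complete orientable minimal surface in $\mathbb R^3$ with finite total curvature and vanishing flux omits at most two values. This bound is sharp.*

## 2. Tools

The parameter space $B$ is always a compact cube, and families are continuous. To show that a map is a weak equivalence, we show that any family over $B$ in the target, with a lift over $\partial B$, can be deformed so that the lift extends over $B$. We use three classical facts; see [F] and [AFLo].

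**(R) Runge–Mergelyan.** Let $S\subset M$ be a Runge compact set. A family of functions continuous on $S$ and holomorphic in its interior can be approximated uniformly by a family in $\mathcal O(M)$. One can interpolate at finitely many distinct moving points, with arbitrary values at those outside $S$. Parameters are handled by a partition of unity on $B$. When no interpolation is required, a cutoff on $B$ makes the approximant vanish for those parameters for which the given function vanishes identically.

**(W) Weierstrass.** A family of divisors that is defined locally on $B\times M$ by families of holomorphic functions is defined by one family in $\mathcal O(M)$. Indeed, $\bar\partial$ is solvable with continuous parameters, and $H^2(B\times M,\mathbb Z)=0$.

**(O) Oka–Grauert.** The inclusion $\mathcal O(M,A)\subset\mathcal C(M,A)$ is a weak equivalence.

Homology bases will be the fundamental cycles of a graph onto which the surface deformation retracts. Their union is Runge, and each curve contains a *private arc* that meets no other curve. We correct periods by the method of period dominating sprays [AF14], in the following form.

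**Lemma 4.** *Let $\Pi_p$, $p\in B$, be a family of $C^1$ maps from a ball about $0\in\mathbb R^N$ to $\mathbb R^r$, with surjective differentials at $0$. Suppose that the family $\Pi'_p$ is sufficiently $C^1$-close to $\Pi_p$, and that the continuous map $y(p)$ is sufficiently close to $\Pi_p(0)$. Then $\Pi'_p(\tau)=y(p)$ has a small continuous solution $\tau(p)$ that vanishes whenever $\Pi'_p(0)=y(p)$. The data $\Pi'$ and $y$ may depend on further parameters.*

*Proof.* Compose with a continuous right inverse of $d\Pi_p(0)$ and apply the inverse function theorem. ∎

**Lemma 5.** *Let $f_p\not\equiv0$ be a compact family of meromorphic maps $M\to\bar A$, continuous in $\mathcal O(M,\mathbb{CP}^n)$. There is $\xi\in\mathcal O(M,\mathfrak{so}_n(\mathbb C))$ such that $e^{t\xi}f_p$ is full for all $p$ and all $0<t\le1$. If $M$ is affine, we can also arrange that its Gauss map has no limit at any puncture.*

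*Proof.* Take a locally finite sequence of disjoint discs $U_j\subset M$. In the affine case, let it accumulate at every puncture.

The group $SO(n)$ acts transitively and isometrically on $Q$. So there is a finite set $\Xi_j\subset\mathfrak{so}_n(\mathbb R)$ such that $\exp(t\Xi_j)y$ is $1/j$-dense in $Q$ for all $y\in Q$ and $t\in[1/j,1]$. A fine net in a large ball will do.

By compactness there are finitely many discs in $U_j$ with the following property: for every $p$, the Gauss image under $f_p$ of one of them has diameter less than $1/j$. Choose $\xi$ by interpolation so that it takes every value of $\Xi_j$ in each of these discs, for every $j$. Then the Gauss image of $U_j$ under $e^{t\xi}f_p$ is $2/j$-dense in $Q$ whenever $t\ge1/j$. Both claims follow. ∎

## 3. Proof of Theorem 1

The idea is to detach the singularity at each puncture and turn it into an entire curve $F:\mathbb C\to A$. We contract this curve by $F((1-t)x)$ and glue it back. The contraction turns every curve into a constant, and it keeps polynomial curves polynomial. The second property is what gives injectivity on homotopy groups.

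Let $\Omega$ be the space of nonflat holomorphic 1-forms on the affine curve $M$ with values in $A$. Write $\operatorname{ord}\phi\in\{0,1,\dots,\infty\}$ for the largest pole order of $\phi$ on $E$. It is $\infty$ if $\phi$ has an essential singularity.

Put $G=SO_n(\mathbb C)$. Its semisimple Lie algebra $\mathfrak g$ has a basis of nilpotent matrices $N_i$. Define
$$s\Big(\sum\xi_iN_i\Big)=\prod_i e^{\xi_iN_i}.$$
Then $s:\mathfrak g\to G$ is a *polynomial* map with $s(0)=I$ and $ds_0=\mathrm{id}$. The use of such algebraic flows is standard in Oka theory [F].

**Lemma 6.** *For a compact family $\phi_p\in\Omega$ there are regular maps $h_1,\dots,h_N:M\to\mathfrak g$ such that, with $S_\tau=s(\sum\tau_jh_j)$, the map $\tau\mapsto[S_\tau\phi_p]\in H^1(M,\mathbb C^n)$ has surjective differential at $0$ for every $p$.*

*Proof.* By compactness it suffices to treat one form $\phi=f\,dz$. Suppose that $\sum_j\lambda_j\cdot\int_{C_j}h\phi=0$ for all regular $h:M\to\mathfrak g$, where the $C_j$ form a homology basis.

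Regular functions are dense in $\mathcal O(M)$, and hence in $\mathcal C(\bigcup C_j)$. So $\lambda_j$ annihilates $\mathfrak gf(x)=f(x)^\perp$ for every $x$ in the private arc of $C_j$. That is, $\lambda_j\in\mathbb Cf(x)$ along this arc. Nonflatness forces $\lambda_j=0$. ∎

Near each puncture choose a coordinate $x$ with $x=\infty$ at the puncture. Taking disjoint unions over $E$, put
$$D=\{1\le|x|\le\infty\},\qquad R=\{1\le|x|\le2\},\qquad L=\overline M\setminus\{|x|>2\}.$$
We write $\mathcal A(\cdot)$ for maps that are continuous on a compact set and holomorphic in its interior, with the supremum norm. The next statement is Cartan's lemma with poles.

**Lemma 7.** *There is an integer $\kappa$ with the following property. For $g\in\mathcal A(R,G)$ near $I$ there are $a\in\mathcal A(L,\mathfrak g)$ and $b\in x^\kappa\mathcal A(D,\mathfrak g)$ such that*
$$s(b)\,g=s(a)\quad\text{on }R.$$
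*They depend continuously on $g$ and vanish when $g=I$.*

*Proof.* Choose $\kappa$ with $H^1(\overline M,\mathcal O(\kappa E))=0$. The map $(a,b)\mapsto\log(s(b)^{-1}s(a))\in\mathcal A(R,\mathfrak g)$ is holomorphic near $0$, with differential $(a,b)\mapsto a-b$.

This differential is onto. Indeed, the vanishing of $H^1$ solves $a-b=c$ on the interiors, and the equation itself gives continuity of $a$ and $b$ up to the boundaries. The kernel is finite dimensional. Apply the inverse function theorem on a closed complement of the kernel. ∎

The lemma also applies to a disjoint union of Riemann spheres, one for each puncture. In that case $L$ is replaced by $\Delta=\{|x|\le2\}$.

Fix $v\in A$. Call a finite product of matrices $e^{hN_i}$ with $h\in\mathcal A(R)$ *elementary*.

**Lemma 8.** *(i) Let $f\in\mathcal A(R,A)$. For $f'\in\mathcal A(R,A)$ near $f$ there is $\sigma_f(f')\in\mathcal A(R,G)$, depending continuously on $f'$, with $\sigma_f(f')f=f'$ and $\sigma_f(f)=I$.*

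*(ii) If a map $f$ into $A$ is holomorphic near $R$ and null-homotopic, then $f=gv$ on $R$ for some elementary $g$.*

*Proof.* (i) Choose $c\in\mathcal A(R)^n$ with $c\cdot f=1$. Replacing $c$ by $c-\frac12(c\cdot c)f$, we may assume that $c\cdot c=0$. The orthogonal reflection $\rho_{f'-c}$ in the vector $f'-c$ is defined when $f'\cdot c\ne0$, and it interchanges $f'$ and $c$. Take $\sigma_f(f')=\rho_{f'-c}\,\rho_{f-c}$.

(ii) Elements of $\mathcal A(R,G)$ near $I$ are elementary, because $s$ is locally invertible. By (i), the orbits of the elementary group in $\mathcal A(R,A)$ are open, and hence also closed. By (O), a path in $\mathcal A(R,A)$ joins $f$ to $v$. ∎

The following proposition is the main step.

**Proposition 9.** *Let $\mathcal U$ be a neighbourhood of $\phi_0\in\Omega$. There are a neighbourhood $\mathcal V$ of $\phi_0$, an integer $C$, and a homotopy $T_t:\mathcal V\to\mathcal U$ such that for all $\phi\in\mathcal V$ and $t\in[0,1]$:*

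1. *$T_0\phi=\phi$, and $T_t\phi-\phi$ is exact;*
2. *$\operatorname{ord}T_t\phi\le\operatorname{ord}\phi+C$;*
3. *$\operatorname{ord}T_1\phi\le C$.*

*Proof.* We may assume that $\mathcal U$ is defined by uniform closeness on a compact set $K$ that contains a homology basis. Choose $D$ disjoint from $K$.

At each puncture take $\vartheta=dx$ or $\vartheta=x\,dx$, so that $\phi_0/\vartheta:R\to A$ is null-homotopic. This is possible because $\pi_1(A)$ has order at most two and is generated by $e^{it}v$.

By Lemma 8, $\phi_0=g_\infty v\,\vartheta$ on $R$ with $g_\infty$ elementary. Approximate the exponents in $g_\infty$ by Laurent polynomials. This gives maps $g_\nu:D\setminus E\to G$, meromorphic at $E$, with $g_\nu\to g_\infty$ uniformly on $R$.

All limits below are taken as $\nu\to\infty$ and $\phi\to\phi_0$, and they are uniform in $t$. At the end we fix a large $\nu$ and a small $\mathcal V$.

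*Step 1: detach the ends.* On $D\setminus E$ put $f=g_\nu^{-1}\phi/\vartheta$. Then $f\to v$ on $R$. Apply Lemma 7 on the spheres to $\sigma_v(f)$. We obtain $a$ on $\Delta$ and $b$ on $D$, both tending to $0$, with $s(b)f=s(a)v$ on $R$. Hence
$$F=\begin{cases}s(a)\,v&\text{on }\Delta,\\ s(b)\,f&\text{on }D\setminus E\end{cases}$$
defines an entire curve $F:\mathbb C\to A$ for each puncture. It depends continuously on $\phi$.

*Step 2: contract.* On $D\setminus E$ put
$$\psi_t(x)=g_\nu(x)\,s(b(x))^{-1}F((1-t)x)\,\vartheta .$$
This form depends continuously on $(\phi,t)$, and $\psi_0=\phi$.

For fixed $\nu$, the matrices $g_\nu^{\pm1}$ and $s(b)^{\pm1}$ have poles of order bounded independently of $\phi$. So if $\operatorname{ord}\phi<\infty$, then $F$ is a polynomial of degree at most $\operatorname{ord}\phi+\text{const}$. Therefore $\operatorname{ord}\psi_t\le\operatorname{ord}\phi+\text{const}$. For every $\phi$, the curve $F((1-t)x)$ is constant at $t=1$, so $\operatorname{ord}\psi_1\le\text{const}$.

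*Step 3: glue back.* If $x\in R$, then $(1-t)x\in\Delta$. So on $R$ we have
$$\psi_t=\Gamma_t\Gamma_0^{-1}\phi,\qquad\text{where}\quad \Gamma_t(x)=g_\nu(x)\,s(b(x))^{-1}s\big(a((1-t)x)\big).$$
Since $\Gamma_t\to g_\infty$, we have $\Gamma_t\Gamma_0^{-1}\to I$. Apply Lemma 7 on $\overline M$ to $\Gamma_t\Gamma_0^{-1}$. We obtain $a_t,b_t\to0$ with $a_0=b_0=0$ and $s(b_t)\psi_t=s(a_t)\phi$ on $R$. Thus
$$\phi^t=\begin{cases}s(a_t)\,\phi&\text{on }L,\\ s(b_t)\,\psi_t&\text{on }D\setminus E\end{cases}$$
is a holomorphic form on $M$ with values in $A$. It is continuous in $(\phi,t)$, equals $\phi$ at $t=0$, and tends to $\phi_0$ on $K$. It obeys the bounds of Step 2 with a larger constant.

*Step 4: restore the periods.* Take $S_\tau$ from Lemma 6 for $\phi_0$. Lemma 4 gives a small continuous $\tau(\phi,t)$ with $[S_\tau\phi^t]=[\phi]$ and $\tau(\phi,0)=0$. Put $T_t\phi=S_{\tau(\phi,t)}\phi^t$. The pole orders of $S_\tau$ are bounded, so properties 1–3 hold. ∎

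Since $T_t$ preserves periods, it acts on immersions once we keep $u(x_0)$ fixed at a base point. It preserves the flux. Give $\mathcal M$ a metric, and write $\operatorname{ord}u=\operatorname{ord}\partial u$.

**Proposition 10.** *Let $u:(B,\partial B)\to(\mathcal M,\mathcal M_\infty)$ be continuous and let $\varepsilon>0$. There are an integer $C$ and a flux-preserving homotopy $u^t$ of maps of pairs, starting at $u$ and moving points by less than $\varepsilon$, such that*
$$u^1(B)\subset\mathcal M_C\qquad\text{and}\qquad\operatorname{ord}u_p^t\le\operatorname{ord}u_p+C\quad(p\in\partial B).$$

*Proof.* Let $\mathcal M'$ be the set of $u\in\mathcal M$ for which $\partial u$ extends holomorphically across no puncture. It is open, because it is defined by the nonvanishing of some Laurent coefficient at each puncture. Moreover, $\mathcal M_\infty=\{u\in\mathcal M':\operatorname{ord}u<\infty\}$.

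We first move the family into $\mathcal M'$. Take $S_\tau$ from Lemma 6 for the forms $\phi_p=2\partial u_p$. Take $\xi$ from Lemma 5 for the family $S_\tau\phi_p$, $|\tau|\le1$. Let $\chi\ge0$ be a small continuous function on $B$ that vanishes exactly on $\partial B$. Consider the forms $e^{t\chi(p)\xi}S_{\tau(p,t)}\phi_p$, where $\tau(p,t)$ is chosen by Lemma 4 to preserve the periods. This is a small homotopy, fixed on $\partial B$, that ends in $\mathcal M'$. After decreasing $\varepsilon$, we may therefore assume that the $\varepsilon$-neighbourhood of $u(B)$ lies in $\mathcal M'$.

Let $k=\dim B$ and $\varepsilon_k=\varepsilon/(k+1)$. For $j=k,k-1,\dots,0$ make the following two choices.

- Cover $u(B)$ by a finite collection $\mathfrak V_j$ of open sets carrying deformations from Proposition 9 that move points by less than $\varepsilon_j$.
- Choose $0<\varepsilon_{j-1}\le\varepsilon_j$ so that each ball of radius $(k+1)\varepsilon_{j-1}$ centred in $u(B)$ lies in a member of $\mathfrak V_j$.

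Next choose a finite open cover $\mathfrak W_0\cup\dots\cup\mathfrak W_k$ of $B$ such that the members of each $\mathfrak W_j$ are pairwise disjoint and have images of diameter less than $\varepsilon_{-1}$. The open stars in the barycentric subdivision of a fine triangulation will do. Choose cutoffs $\chi_W:B\to[0,1]$, supported in the members $W$, such that the sets $\{\chi_W=1\}$ cover $B$.

We deform the family in stages $j=0,\dots,k$. Before stage $j$, points have moved by at most $j\varepsilon_{j-1}$. So the current image of each $W\in\mathfrak W_j$ lies in a member of $\mathfrak V_j$. Apply the corresponding deformation $T_{t\chi_W(p)}$ over $W$.

The total displacement is less than $\varepsilon$, so the family stays in $\mathcal M'$. Each stage raises $\operatorname{ord}$ by a bounded amount. For every $p$, some stage applies $T_1$, and from then on $\operatorname{ord}$ is uniformly bounded. ∎

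*Proof of Theorem 1.* On $\mathcal M_\infty$, a bound on $\operatorname{ord}$ is equivalent to a bound on the total curvature. Proposition 10 therefore shows that every component of $\mathcal M$ meets some $\mathcal M_d$, and that $\varinjlim_d\pi_k(\mathcal M,\mathcal M_d)$ is trivial for all $k\ge1$. This proves (b).

For (a) we use a theorem of Toruńczyk [T, §§2–3]. Let $X$ be a metrisable ANR and $Y\subset X$. Suppose that for every open $U\subset X$ and every cube $B$ of dimension at least $0$, each map $(B,\partial B)\to(U,U\cap Y)$ is homotopic through maps of pairs to a map into $U\cap Y$. Then $Y$ is an ANR, and there is a homotopy $H_t$ of $\mathrm{id}_X$ with $H_t(X)\subset Y$ for $t>0$.

The space $X=\mathcal M$ is an ANR by [FL], and Proposition 10 verifies the hypothesis for $Y=\mathcal M_\infty$. All our deformations preserve flux, so the same proof applies to immersions with vanishing flux. ∎

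## 4. Moving ends: elimination of the period conditions

From now on $M$ is arbitrary. Call $f$ *exact* if $\operatorname{Re}(f\,dz)$ is exact off the poles. The source of the new topology in Theorem 2 is that ends can neither merge nor split.

**Lemma 11.** *Let $f_j\to f$ in $\mathcal O(M,\mathbb{CP}^n)$, where all the maps are exact meromorphic maps to $\bar A$. Let $a$ be a pole of $f$ of order $m$. Then $m\ge2$, and for large $j$ the map $f_j$ has exactly one pole near $a$, of order $m$.*

*Proof.* Assume that $z(a)=0$. Near $a$ write $f_j=F_j/P_j$, where the $P_j\to z^m$ are monic polynomials of degree $m$, the $F_j\to F$ are holomorphic, and $F(a)=v\in A$. The vectors $\operatorname{Re}v$ and $\operatorname{Im}v$ are linearly independent. Hence $\operatorname{Re}(\lambda v)=0$ implies $\lambda=0$, and this excludes $m=1$.

Suppose that along a subsequence the root set of $P_j$ has diameter $\delta_j>0$. Substitute $z=z_j+\delta_j\zeta$, where $z_j$ is a root. Along a further subsequence,
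$$\delta_j^{m-1}f_j\,dz\to v\,d\zeta/P(\zeta),$$
where $P$ has degree $m$ and $r\ge2$ distinct roots.

The real periods of the limit vanish, so all residues of $1/P$ vanish. Thus $1/P$ has a rational primitive vanishing at $\infty$. This primitive has $m-r$ poles, counted with multiplicity, and a zero of order $m-1$ at $\infty$. That is impossible for $r\ge2$. ∎

Let $\mathcal X_{\rm br,s}$ be the space of all meromorphic maps $f\not\equiv0$ from $M$ to $\bar A$ whose poles have order at least $2$. Convergence means convergence in $\mathcal O(M,\mathbb{CP}^n)$ together with vague convergence of the counting measures of the polar sets. In a family, the poles are therefore locally continuous functions of the parameter, with locally constant orders. They may escape to infinity. Define the subspaces $\mathcal X_{\rm br}$, $\mathcal X_{\rm s}$ and $\mathcal X=\mathcal O(M,A)$ as before.

By Lemma 11, each $\mathrm{CMI}_\bullet$ is a principal $\mathbb R^n$-bundle over the set of exact elements of $\mathcal X_\bullet$.

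**An exhaustion scheme.** A *domain* will mean a connected, smoothly bounded Runge compact set. Fix an exhaustion of $M$ by domains $K_0\Subset K_1\Subset\cdots$. We shall twice modify a family in stages $j=0,1,\dots$, with the poles kept fixed, so that stage $j$ achieves a certain property on $K_{j+1}$.

In stage $j$, every parameter has a small cubical neighbourhood $B'$ for which there are domains $K\Subset L$ with these properties:

- $K_{j+1}\subset L$;
- $K_{j-1}\subset K\subset K_j$ if $j\ge1$, and $K$ is a disc without poles if $j=0$;
- no pole lies on $bK\cup bL$ for $p\in B'$.

We call $(B',K,L)$ a *chart*. The poles in $L$ are continuous functions $a_1(p),\dots,a_r(p)$ on $B'$.

A stage consists of finitely many moves. Each move is made in a chart and is as small as we wish on its set $K$. Hence the process can be made to converge locally uniformly, and the total change on $K_0$ after stage $0$ can be made arbitrarily small. Fullness and the condition $f\not\equiv0$ are open conditions that can be tested on any disc. They therefore persist throughout the process and in the limit.

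**Proposition 12.** *For each of the four types, $\mathrm{CMI}_\bullet\to\mathcal X_\bullet$ is a weak equivalence. So is its restriction to the subspace of full maps.*

*Proof.* Let $\hat G=\mathbb C^*\cdot G$, with Lie algebra $\hat{\mathfrak g}$. Given a family $f_p\in\mathcal X_\bullet$, we construct a homotopy $g_{p,t}\in\mathcal O(M,\hat G)$ such that:

- $g_{p,t}=I$ if $t=0$ or if $f_p$ is exact;
- $g_{p,1}f_p$ is exact;
- if all $f_p$ are full, then so are all $g_{p,t}f_p$.

This suffices. Multiplication by $g_{p,t}$ preserves zeros and poles, and by Lemma 5 the inclusion of the full elements into $\mathcal X_\bullet$ is a weak equivalence.

We use the exhaustion scheme, the property being exactness. Fix a chart and a cutoff $\chi:B\to[0,1]$ supported in $B'$. It is enough to construct a move that multiplies all real periods in $L\setminus\{a_i(p)\}$ by $1-\chi(p)$, and that is trivial when no change of periods is required. Finitely many such moves, whose sets $\{\chi=1\}$ cover $B$, complete a stage.

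We shall use the identity
$$\operatorname{Re}(\hat{\mathfrak g}\,v)=\mathbb R^n\qquad(v\in A).\tag{1}$$
It holds because $\operatorname{Re}v\neq0$ and $\hat{\mathfrak g}\supset\mathbb RI\oplus\mathfrak{so}_n(\mathbb R)$. This is why flat maps cause no difficulty for real periods.

The domain $L$ deformation retracts onto the union of $K$ and finitely many disjoint arcs $J_l$ attached to $K$. Choose a homology basis in this union so that each $J_l$ lies on exactly one basis curve, each curve contains at most one $J_l$, and the remaining curves lie in $K$.

Take $B'$ small. We may then assume that the curves avoid all zeros and poles, and that the $a_i(p)$ stay inside disjoint closed discs $\Delta_i$ that miss the curves and $bK$. These choices depend only on the zeros and poles, so earlier moves do not affect them. The set $S=K\cup\bigcup J_l\cup\bigcup\Delta_i$ is Runge.

Let $\Pi$ denote the vector of real periods along the basis curves and the circles $b\Delta_i$. For $f_p$, the entries belonging to curves in $K$ vanish. We first find a family $\xi_p\in\mathcal A(S,\hat{\mathfrak g})$ with
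$$\Pi(e^{\xi_p}f_p)=(1-\chi(p))\,\Pi(f_p),\tag{2}$$
such that $\xi_p=0$ on $K$, and $\xi_p\equiv0$ whenever $\chi(p)\Pi(f_p)=0$.

*On a disc $\Delta_i$ outside $K$.* Let the pole have order $m\ge2$ and leading coefficient $v_p$. Put $\xi_p=(z-z(a_i(p)))^{m-1}\eta_p$ with $\eta_p\in\hat{\mathfrak g}$. This changes the residue by exactly $\eta_pv_p$. By (1), we can choose $\eta_p$ continuously in $p$ and linearly in the required change of the real period.

*On an arc $J_l$.* This step is a form of Gromov's convex integration; compare [FL]. Let $y(p)\in\mathbb R^n$ be the required change. Parametrise the arc by $\sigma$ and write $\operatorname{Re}(f_p\,dz)=w_p(\sigma)\,d\sigma$, so that $w_p\neq0$. Fix an interior point $\sigma_0$ and a number $\varepsilon>0$.

Choose finitely many $\zeta_i\in\mathfrak{so}_n(\mathbb R)$ such that the vectors $e^{\zeta_i}w$ positively span $\mathbb R^n$ for every $w\ne0$. A partition of unity gives continuous functions $\mu_i(p)\ge0$, vanishing where $|y(p)|\le\varepsilon$, with
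$$\Big|\sum\mu_i(p)\,e^{\zeta_i}w_p(\sigma_0)-y(p)\Big|<2\varepsilon.$$
Let $\kappa(p)\in[0,1]$ be continuous, equal to $0$ where $y=0$ and to $1$ where $|y|\ge\varepsilon$. Take cutoffs $\beta_i$ on disjoint short intervals near $\sigma_0$, and bump functions $\psi_i\ge0$ of integral one supported in $\{\beta_i=1\}$. Put
$$\xi_p=\sum_i\Big(\log\big(1+\mu_i(p)\psi_i\big)\,I+\kappa(p)\,\beta_i\,\zeta_i\Big).$$
As the intervals shrink to $\sigma_0$, the change of the real period tends uniformly to $\sum\mu_ie^{\zeta_i}w_p(\sigma_0)$. The error is therefore less than $3\varepsilon$. We remove it by Lemma 4, using variations supported on a fixed subarc away from $\sigma_0$. There $f_p$ is unchanged, and (1) gives the required surjectivity independently of $\varepsilon$. This proves (2).

*Passage to $M$.* The linear map $\eta\mapsto\Pi(\eta\,e^{\xi_p}f_p)$ on $\mathcal O(M,\hat{\mathfrak g})$ is onto. To see this, apply (1) and (R) on the union of the basis curves and the discs. Approximate functions supported on a private arc, and the functions $(z-z(a_i))^{m-1}\eta_0$ supported on a single disc. By compactness, finitely many maps $\eta_j$ give surjectivity for all $p\in B'$.

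Approximate $\xi_p$ on $S$ by $\tilde\xi_p\in\mathcal O(M,\hat{\mathfrak g})$, with $\tilde\xi_p\equiv0$ whenever $\xi_p\equiv0$. Lemma 4 gives a small $\tau(p)$ such that
$$g_{p,t}=\exp\Big(t\sum\tau_j(p)\eta_j\Big)\exp(t\tilde\xi_p)$$
produces the periods (2) at $t=1$. This homotopy is as close to $I$ on $K$ as we wish, and it equals $I$ when $\chi(p)\Pi(f_p)=0$. It is the required move. ∎

## 5. Proof of Theorem 2

By Proposition 12, it remains to determine the spaces $\mathcal X_\bullet$. For $\mathcal X$ this is (O).

### 5.1. Branch points

Given $c\in A$, there are linear coordinates $(\alpha,\beta,w)\in\mathbb C\times\mathbb C\times\mathbb C^{n-2}$ with $\alpha(v)=c\cdot v$ in which $\bar A=\{\alpha\beta=w\cdot w\}$.

**Lemma 13.** *The space $\mathcal X_{\rm br}=\mathcal O(M,\bar A)\setminus\{0\}$ is weakly contractible.*

*Proof.* Let $F_p=(\alpha_p,\beta_p,w_p)$ be a family over a sphere. By Lemma 5 we may assume that $\alpha_p\not\equiv0$ for all $p$. Since $\mathcal O(M)$ is not $\sigma$-compact, some $e\in\mathcal O(M)$ is not a real multiple of $1$ or of any $\alpha_p$.

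The broken line from $1$ to $e$ to $\alpha_p$ avoids the zero function. Multiplying by it deforms $F_p$ to
$$\alpha_pF_p=(\alpha_p^2,\ w_p\cdot w_p,\ \alpha_pw_p).$$
The right side lies in $\bar A$ for arbitrary $(\alpha_p,w_p)$. Now move $(\alpha_p,w_p)$ linearly to $(e,0)$. ∎

### 5.2. Configurations

Let $\Lambda$ be a countable disjoint union of compact manifolds. Let $\operatorname{Conf}(M,\Lambda)$ be the space of closed discrete sets $P\subset M$ with labels $\lambda:P\to\Lambda$. Points may escape to infinity but may not collide. Put
$$T\Lambda=(\Lambda\times\overline{\mathbb D})/(\Lambda\times\partial\mathbb D).$$

A *$z$-disc* about $x$ is a neighbourhood that $z$ maps biholomorphically onto a round disc centred at $z(x)$. Let $2r(P,x)$ be the supremum of the radii, at most $1$, of the $z$-discs about $x$ that contain at most one point of $P$. The function $r$ is positive and continuous.

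If the $z$-disc of radius $r(P,x)$ about $x$ contains a point $a\in P$, put
$$\zeta=\frac{z(x)-z(a)}{r(P,x)},\qquad \operatorname{sc}(P,\lambda)(x)=(\lambda(a),\zeta).$$
Otherwise let $\operatorname{sc}(P,\lambda)(x)$ be the base point. We use the following classical result.

**Scanning theorem.** *The map $\operatorname{sc}:\operatorname{Conf}(M,\Lambda)\to\mathcal C(M,T\Lambda)$ is a weak equivalence.*

This goes back to Segal and McDuff [Mc]. For arbitrary open manifolds it is the case of zero-dimensional submanifolds in Randal-Williams [RW, §§3, 5, 6]. The sheaf of configurations is microflexible, so it obeys Gromov's h-principle, and its value on a disc is equivalent to $T\Lambda$. Here $dz$ trivialises $TM$.

### 5.3. Ends without branch points

Take $\Lambda=\{2,3,\dots\}$ and label each pole by its order. Forgetting the $V$-coordinate gives a map $\pi:Z\to T\Lambda=\bigvee_{m\ge2}S^2$. It is a fibre bundle with fibre $V$ and clutching functions $\zeta^{-m}$.

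Define $\operatorname{Sc}:\mathcal X_{\rm s}\to\mathcal C(M,Z)$ as follows. Let $P$ be the polar set of $f$. If the $z$-disc of radius $r(P,x)$ about $x$ contains a pole of order $m$, put
$$\operatorname{Sc}(f)(x)=([\zeta^mf(x)],\zeta)_m,$$
extended by continuity at the pole. Otherwise put $\operatorname{Sc}(f)(x)=[f(x)]\in V$. This map is continuous by the definition of $Z$, and it covers $\operatorname{sc}$.

We show that $\operatorname{Sc}$ is a weak equivalence. Let $\Phi:B\times M\to Z$ equal $\operatorname{Sc}(f_p)$ over $\partial B$. By the scanning theorem and homotopy lifting, we can deform $\Phi$ rel $\partial B$ so that $\pi\Phi_p=\operatorname{sc}(P_p)$, where the labelled configurations $P_p$ extend the given ones.

By (W), choose a family $h_p\in\mathcal O(M)$ with divisor $\sum_{a\in P_p}m(a)\,a$. The function $\zeta^m/h_p$ is continuous and nonzero near the poles. Hence $F\mapsto\operatorname{Sc}(F/h)$ identifies the continuous maps $B\times M\to V$ with the lifts of $\operatorname{sc}(P)$ to $Z$.

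Thus $\Phi=\operatorname{Sc}(F/h)$ for a continuous map $F:B\times M\to A$ with $F_p=h_pf_p$ over $\partial B$. By (O), we can deform $F$ rel $\partial B$ to a holomorphic family. Then $F_p/h_p$ is the required extension.

### 5.4. Ends and branch points

Take $\Lambda=\{2,3,\dots\}\times V$, so that $T\Lambda=Z/V$. Label each pole by its order and by the class in $V$ of its leading coefficient with respect to $z$. By the scanning theorem, it suffices to prove the following.

**Proposition 14.** *The map $\mathcal X_{\rm br,s}\to\operatorname{Conf}(M,\Lambda)$ is a weak equivalence.*

*Proof.* Take a family of labelled configurations, with total space $P\subset B\times M$, and a lift $f_p$ over $\partial B$. After a reparametrisation, the lift is given on a closed collar of $\partial B$. Choose $h_p$ as in §5.3, and put $F_p=h_pf_p$ on the collar. By Lemma 13, $F$ extends to a family $B\to\mathcal X_{\rm br}$.

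Prescribing the labels of $F/h$ amounts to prescribing $F|_P$ up to a positive factor. Extend this factor from the collar by Tietze's theorem. We obtain a continuous map $\ell:P\to A$ that equals $F$ over the collar. It suffices to modify $F$ away from $\partial B$ so that $F=\ell$ on $P$.

We use the exhaustion scheme, the property being $F=\ell$ at the points of $P$. At each stage the property already holds on all of $M$ for parameters near $\partial B$. So we only need charts in the interior of $B$.

Fix a chart and a compact set $B''$ in the interior of $B'$. The equality $F_p(a_i)=\ell(a_i)$ already holds for the points $a_i$ in $K$. We must achieve it for all $i$ and all $p\in B''$, without destroying any such equality that already holds.

Let $K^\delta\supset K$ be an increasing family of slightly larger domains that contain no further points $a_i(p)$. For $p_0\in B''$, choose $c\in A$ and $\delta$ so that

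- $\alpha=c\cdot F_{p_0}$ has no zeros on $bK^\delta$, and
- $c\cdot\ell(a_i)\ne0$ for all $i$.

These conditions persist on a small cube $U$ about $p_0$, and under small changes of $F$ on $K^\delta$. Cover $B''$ by the interiors of finitely many such cubes, and treat them in order of decreasing $\delta$. Each move will be small on its own $K^\delta$, so it preserves the conditions needed for the later moves.

Over one cube $U$, write $F=(\alpha,\beta,w)$. By (W), $\alpha=\alpha_0\alpha_1$, where the divisor of $\alpha_0$ is the part of the divisor of $\alpha$ lying in $K^\delta$. On $K^\delta$, the function $\alpha_1$ is a fixed unit of $\mathcal O(M)$ times the exponential of a holomorphic family, because $K^\delta$ is Runge and $U$ is contractible. Applying (R) to logarithms, we can therefore move a unit from $\alpha_1$ to $\alpha_0$ so that
$$\alpha_1\text{ is close to }1\text{ on }K^\delta,\qquad \alpha_0(a_i)=c\cdot\ell(a_i)\ \text{ for all }i.$$
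By (R), choose a family $\eta\in\mathcal O(M)^{n-2}$, small on $K^\delta$, such that $w+\alpha_0\eta$ agrees with the $w$-component of $\ell$ at every $a_i$. For $a_i\in K$, the two interpolation conditions say that $\alpha_1(a_i)=1$ and $\eta(a_i)=0$, so they are compatible with the approximations.

For $k\in\mathcal O(M)$ and $y\in\mathcal O(M)^{n-2}$ put
$$\Theta(k,y)=\Big(\alpha_0k^2,\ \ \alpha_1\beta+2\,w\cdot y+\alpha_0\,y\cdot y,\ \ k\,(w+\alpha_0y)\Big).$$
The middle entry equals $(w+\alpha_0y)\cdot(w+\alpha_0y)/\alpha_0$, so $\Theta$ takes values in $\bar A$. Also $\Theta(\alpha_1,0)=\alpha_1F$. Concatenate the two paths
$$(1-t+t\alpha_1)\,F\qquad\text{and}\qquad\Theta\big((1-t)\alpha_1+t,\ t\eta\big),\qquad0\le t\le1 .$$

The resulting path $F^t$ has three properties.

- It stays close to $F$ on $K^\delta$, so it lies in $\mathcal X_{\rm br}$.
- Its endpoint equals $\ell$ at every $a_i$. Indeed, the first and third components agree, and they determine the second because the first is nonzero.
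- If $F(a_i)=\ell(a_i)$, then $\alpha_1(a_i)=1$ and $\eta(a_i)=0$, so $F^t(a_i)$ is constant.

Replace $F_p$ by $F_p^{\chi(p)}$, where the cutoffs $\chi$ are supported in the cubes $U$ and their sets $\{\chi=1\}$ cover $B''$. This completes the work in the chart. In the limit $F=\ell$ on $P$, and $F/h$ is the required lift. ∎

### 5.5. Conclusion

We have obtained the four equivalences. The only compatibility that needs comment concerns the two maps $\mathcal X_{\rm s}\to\mathcal C(M,Z/V)$. Their $V$-coordinates evaluate $[(z-z(a))^mf]$ at $x$ and at $a$, respectively. Sliding the point of evaluation along the segment from $x$ to $a$ gives a homotopy between them.

The five inclusions are thus modelled by applying $\mathcal C(M,\cdot)$ to the maps
$$V\to\mathrm{point},\qquad V\to Z,\qquad\mathrm{point}\to Z/V,\qquad Z\to Z/V.$$
Each of these maps is a retract of the induced map of mapping spaces, by constant maps and evaluation. None is a homology equivalence, because neither $V$ nor $Z/V$ is acyclic. In fact $H_2(Z/V)$ has infinite rank. So none of the inclusions is a weak equivalence.

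By van Kampen's theorem, $\pi_1(Z)$ is a quotient of $\pi_1(V)$. The pieces $m=2$ and $m=3$ kill the square and the cube of the generator. Hence $Z$ and $Z/V$ are simply connected. Since $M$ is homotopy equivalent to a graph, $\mathcal C(M,Z)$ and $\mathcal C(M,Z/V)$ are path connected. Finally, $\pi_0\,\mathcal C(M,V)$ is $H^1(M,\mathbb Z/2)$ for $n=3$ and a point for $n\ge4$. This proves Theorem 2. ∎

## 6. Proof of Theorem 3

Write $M=\overline M\setminus E$ and
$$\phi=2\partial u=v(g)\,\omega,\qquad v(g)=(1-g^2,\ i(1+g^2),\ 2g),$$
where $g$ is the Gauss map. Since the flux vanishes, $\phi=dF$ for a meromorphic map $F:\overline M\to\mathbb C^3$.

Suppose that $g|_M$ omits three distinct values $a_1,a_2,a_3$. After a rotation they are finite. Put $P(g)=\prod_i(g-a_i)$ and consider the meromorphic 1-form
$$\theta=\frac{(dg)^2}{P(g)^2\,\omega}.$$
We compute the residues of $F\theta$. At a point of $\overline M$, let $\mu\ge0$ be the pole order of $\phi$. Since $\phi$ has no zeros, its order there is exactly $-\mu$. The map $F$ has a pole of order $\max(\mu-1,0)$.

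- If $g$ is finite and different from every $a_i$, then $\omega$ has order $-\mu$. So $\theta$ vanishes to order at least $\mu$, and $F\theta$ is holomorphic.
- If $g$ has a pole of order $q$, then $dg/P(g)$ has order $2q-1$ and $\omega$ has order $2q-\mu$. So $\theta$ has order $2q-2+\mu\ge\mu$, and $F\theta$ is holomorphic.
- If $g=a_i$ with multiplicity $q$, then the point is an end, and $\mu=m+1$ with $m\ge1$. In a local coordinate $w$, with some $c\neq0$,
$$\omega\sim c\,w^{-m-1}dw,\qquad F\sim-\frac cm\,v(a_i)\,w^{-m},\qquad\theta\sim\frac{q^2}{c\,P'(a_i)^2}\,w^{m-1}dw .$$
So $F\theta$ has a simple pole with residue $-\dfrac{q^2}{m}\,\dfrac{v(a_i)}{P'(a_i)^2}$.

The residue theorem gives
$$\sum_{i=1}^3\Bigg(\sum_{e\in g^{-1}(a_i)}\frac{q_e^2}{m_e}\Bigg)\frac{v(a_i)}{P'(a_i)^2}=0 .$$
Each inner sum is positive, because the nonconstant function $g$ takes every value on $\overline M$. The vectors $v(a_1),v(a_2),v(a_3)$ are linearly independent, by the Vandermonde determinant. This is a contradiction.

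For sharpness take $M=\mathbb C^*$, $g=w^2$ and $\omega=w^{-2}dw$. Then $\phi$ is exact, has no zeros, and has poles at both ends, while $g$ omits $0$ and $\infty$. ∎

## References

- [AF] A. Alarcón, F. Forstnerič, *Removing singularities of minimal surfaces by isotopies*, arXiv preprint, November 2025.
- [AF14] A. Alarcón, F. Forstnerič, *Null curves and directed immersions of open Riemann surfaces*, Invent. Math. 196 (2014).
- [AFL] A. Alarcón, F. Forstnerič, F. Lárusson, *Isotopies of complete minimal surfaces of finite total curvature*, arXiv:2406.04767.
- [AFLo] A. Alarcón, F. Forstnerič, F. J. López, *Minimal Surfaces from a Complex Analytic Viewpoint*, Springer, 2021.
- [ALa] A. Alarcón, F. Lárusson, *Regular immersions directed by algebraically elliptic cones*, arXiv preprint, 2023.
- [ALo] A. Alarcón, F. J. López, *Algebraic approximation and the Mittag-Leffler theorem for minimal surfaces*, Anal. PDE 15 (2022).
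- [F] F. Forstnerič, *Stein Manifolds and Holomorphic Mappings*, 2nd ed., Springer, 2017.
- [FL] F. Forstnerič, F. Lárusson, *The parametric h-principle for minimal surfaces in $\mathbb R^n$ and null curves in $\mathbb C^n$*, Comm. Anal. Geom. 27 (2019).
- [JM] L. P. Jorge, F. Mercuri, *The Gauss map of a complete minimal surface with finite total curvature*, arXiv:1607.07492.
- [K] Y. Kawakami, *Value distribution for the Gauss maps of various classes of surfaces*, arXiv:1707.04118.
- [L] F. J. López, *Uniform approximation by complete minimal surfaces of finite total curvature in $\mathbb R^3$*, Trans. Amer. Math. Soc. 366 (2014).
- [Ma] J. Matsumoto, *Complete minimal surfaces of finite total curvature on punctured spheres with totally ramified value number greater than 2*, arXiv:2602.07551.
- [Mc] D. McDuff, *Configuration spaces of positive and negative particles*, Topology 14 (1975).
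- [O] R. Osserman, *A Survey of Minimal Surfaces*, 2nd ed., Dover, 1986.
- [RW] O. Randal-Williams, *Embedded cobordism categories and spaces of submanifolds*, Int. Math. Res. Not. (2011); arXiv:0912.2505.
- [S] G. Segal, *The topology of spaces of rational functions*, Acta Math. 143 (1979).
- [T] H. Toruńczyk, *Concerning locally homotopy negligible sets and characterization of $l_2$-manifolds*, Fund. Math. 101 (1978).
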